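\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\title{Locally Integral Representations of $p$-adic Groups Need Not Be Integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\OE}{\mathcal{O}_E}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ind}{Ind}
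\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\begin{abstract}
A smooth $p$-adic representation of a reductive $p$-adic group is integral if it has an invariant norm, and locally integral if each of its Hecke modules has a stable lattice. Whether the two notions agree for irreducible representations is a question arising from work of Dat and Vign\'eras. In this paper we show that they do not. We give counterexamples of depth zero for $\GL(n)$, $n\geq 3$, over every finite extension of $\QQ_p$, and more generally for every split group with a Levi subgroup of type $A_2$. The main step is an estimate of Kakeya type for $p$-adic distributions on a plane, which we prove using the Amice transform and the method of multiplicities. We also show that the coefficient systems attached to our unramified examples for $\GL(n)$ do contain compatible lattices, so that Vign\'eras's criterion for integrality on the tree does not extend to buildings of higher dimension. We treat $\GL(3,\QQ_p)$ and $\GL(n,\QQ_2)$ as examples.
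\end{abstract}

\maketitle

\section*{Introduction}

In an article published in 2009, Jean-Fran\c{c}ois Dat studied smooth representations of a reductive $p$-adic group $G$ with coefficients in $\bar\QQ_p$ \cite{Dat}. If such a representation $V$ is \emph{integral}, meaning that it has a $G$-invariant norm, then for each compact open subgroup $K$ the space $V^K$ contains a lattice stable under the double coset operators $[KgK]$. Admissible representations with the latter property are called \emph{locally integral}. Dat showed that local integrality is a $p$-adic form of temperedness. It is equivalent to finitely many inequalities on the exponents of the Jacquet modules of $V$, which are often called Emerton's condition (cf.\ \cite{Em}). This leaves the question of whether every irreducible locally integral representation is integral, which Marie-France Vign\'eras records as open in her 2022 survey \cite{V2}.

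The answer is known to be positive in many cases. These include the principal series of $\GL(2,\QQ_p)$ treated by Berger and Breuil \cite{BB}, the tamely ramified principal series of $\GL(2)$ over any $p$-adic field (Vign\'eras \cite{V1}; see also Kazhdan and de Shalit \cite{KdS}), the discrete series of $\GL(n)$ (Sorensen \cite{So}), certain unramified principal series of split groups (Grosse-Kl\"onne \cite{GK}), and many generic representations of $\GL(n)$ \cite{CEG}. For generic representations of $\GL(n)$ a positive answer is predicted by the conjecture of Breuil and Schneider \cite{BS}.

In this article we show that the answer is negative. Let $L$ be an extension of $\QQ_p$ of finite degree $d$ and let $n\geq 3$. Consider a representation of $\GL(n,L)$ which is induced from a character of a parabolic subgroup of type $(n-1,1)$ and whose central character takes values in the units. It has a \emph{slope} $\rho\in\QQ$, and it is locally integral whenever $0\leq\rho\leq d$. We prove that it has no invariant norm if
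\[
0<\rho<\tfrac12 \qquad\text{or}\qquad d-\tfrac12<\rho<d .
\]
All these representations are irreducible. When $L=\QQ_p$, therefore, an entire interval of slopes is locally integral, while only the slopes $0$, $\frac12$ and $1$ can be integral. Parabolic induction carries the phenomenon to every split group whose Dynkin diagram has a simple edge, and so to every split simple group of rank at least three. Our examples are not generic, so they do not contradict the conjecture of Breuil and Schneider.

The reason for the failure is geometric. An invariant norm would give a non-zero distribution on the plane $L^2$ whose value on a coset of any lattice is bounded by a fixed power of the volume of that lattice, whatever its shape. We show that such bounds on thin boxes, in all directions at once, force a strictly better exponent on square boxes. Rescaling then shows that the distribution is zero. The estimate is close in spirit to Arsovski's proof of the $p$-adic Kakeya conjecture \cite{Ar}, from which we take the idea of passing to the multiplicative formal group and applying a Schwartz--Zippel inequality there. The inequality we use is the one with multiplicities, due to Dvir, Kopparty, Saraf and Sudan \cite{DKSS}. The passage from distributions to power series is that of Amice--V\'elu and Vishik \cite{AV,Vi}.

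We do not classify the integral representations in this family completely. The slopes $\frac12\leq\rho\leq d-\frac12$ are left undecided, except when $L=\QQ_2$ and $n\geq 4$.

\centerline{*\ *\ *}

Here is a more detailed account of the contents.

Section~\ref{section: notions} fixes notation and collects what we need about local integrality. In Section~\ref{subsection: induction} we check that parabolic induction preserves both local integrality and the absence of invariant seminorms. In Section~\ref{subsection: series} we introduce the representations $V(\chi,\psi)$ and show that they are locally integral in the stated range.

Section~\ref{section: distributions} contains the analytic work and uses no representation theory. We define \emph{balanced distributions} and attach to each a power series in $2d$ variables. We then choose coordinates, one $p$-adic digit at a time, in which the Gauss valuations of this series change as slowly as possible. The outcome is a differential inequality, which we solve to obtain Theorem~\ref{theorem: growth}.

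The counterexamples are given in Section~\ref{section: seminorms}. Theorem~\ref{theorem: GLn} treats general linear groups and Theorem~\ref{theorem: split} treats split groups.

In Section~\ref{section: coefficient systems} we turn to the Bruhat--Tits building. In rank one, Vign\'eras \cite{V1} detects integrality by the existence of compatible lattices in a coefficient system on the tree. Theorem~\ref{theorem: coefficient systems} shows that the Schneider--Stuhler coefficient systems of our unramified examples have such lattices.

Section~\ref{section: examples} makes the results explicit for $\GL(3,\QQ_p)$ and settles the remaining slope for $\GL(n,\QQ_2)$, $n\geq 4$, by a finite computation.

The principal results are therefore:
\begin{itemize}
\item Theorem~\ref{theorem: growth}, which bounds the growth of balanced distributions;
\item Theorems~\ref{theorem: GLn} and \ref{theorem: split}, which produce irreducible locally integral representations that are not integral;
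\item Theorem~\ref{theorem: coefficient systems}, which shows that lattices in the coefficient system do not imply integrality;
\item Corollary~\ref{corollary: Qp} and Proposition~\ref{proposition: Q2}, which describe the integral slopes over $\QQ_p$.
\end{itemize}

\tableofcontents

\section{Fundamental Notions}\label{section: notions}

\subsection{Fields}\label{subsection: fields}

Let $L$ be an extension of $\QQ_p$ of degree $d<\infty$, with ring of integers $\oo$, uniformizer $\varpi$ and residue field $\FF_q$. We write $\val$ for the valuation of $L$ with $\val(\varpi)=1$. Representations have coefficients in a finite extension $E$ of $\QQ_p$, with ring of integers $\OE$, which may be enlarged at will. On both $L$ and $\bar\QQ_p$ we write $v$ for the valuation with $v(p)=1$, and on $\bar\QQ_p$ we put $|a|=p^{-v(a)}$. All seminorms are ultrametric, and `irreducible' means absolutely irreducible.

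\subsection{Integral and locally integral representations}\label{subsection: integral}

Let $G$ be the group of $L$-points of a connected reductive group and let $V$ be an admissible smooth representation of $G$, with contragredient $V^\vee$. For compact open subgroups $J$, $J'$ and $g\in G$, put
\[
\iota(J,g,J')=[J:J\cap gJ'g^{-1}],
\]
and define $[JgJ']:V^{J'}\to V^J$ by $w\mapsto\sum_{x\in JgJ'/J'}xw$.

\begin{definition}\label{definition: integral}
The representation $V$ is \emph{integral} if it has a $G$-invariant norm. It is \emph{locally integral} if, for every compact open subgroup $K$, the space $V^K$ contains an $\OE$-lattice stable under all the operators $[KgK]$.
\end{definition}

A $G$-stable $\OE$-submodule which spans $V$ and contains no line defines an invariant norm. Moreover, an invariant norm on $V\otimes_E\bar\QQ_p$ restricts to one on $V$. So our negative results apply equally to the definitions of integrality by lattices, over $E$ or over $\bar\QQ_p$.

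The description of local integrality by matrix coefficients goes back to \cite{Dat}. We prove the form that we need.

\begin{lemma}\label{lemma: coefficients}
Fix compact open subgroups $K$ and $K'$. The following are equivalent.
\begin{enumerate}
\item[(a)] $V$ is locally integral.
\item[(b)] For all $w\in V$ and $w^\vee\in V^\vee$, the function $g\mapsto\iota(K,g,K')\langle gw,w^\vee\rangle$ is bounded.
\item[(c)] For all $J$ and $J'$, the set $\{[JgJ']\mid g\in G\}$ is bounded in $\Hom_E(V^{J'},V^J)$.
\end{enumerate}
In particular, subquotients of locally integral representations are locally integral.
\end{lemma}

\begin{proof}
If $K\subseteq J$ and $K'\subseteq J'$ then
\[
\iota(J,g,J')\,[J\cap gJ'g^{-1}:K\cap gK'g^{-1}]=[J:K]\,\iota(K,g,K'),
\]
and the second factor on the left is at most $[J:K][J':K']$. Thus the ratio of $\iota(J,g,J')$ to $\iota(K,g,K')$ takes finitely many values, and (b) does not depend on $K$ and $K'$. For $w\in V^{J'}$ and $w^\vee\in(V^\vee)^J$ we have
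\begin{equation}\label{equation: coefficient}
\langle[JgJ']w,w^\vee\rangle=\iota(J,g,J')\langle gw,w^\vee\rangle .
\end{equation}
This shows that (b) implies (c) and, taking $J=J'$ small, that (a) implies (b). If (c) holds then the $\OE$-algebra spanned by the operators $[JgJ]$ on $V^J$ is a finitely generated $\OE$-module, so it stabilizes a lattice. The last assertion follows from (b).
\end{proof}

\subsection{Parabolic induction}\label{subsection: induction}

Let $P$ be a parabolic subgroup of $G$ with Levi component $M$, and let $W$ be an admissible representation of $M$. Induction is not normalized: $\Ind_P^GW$ is the space of locally constant $f:G\to W$ with $f(hx)=hf(x)$ for $h\in P$, and $G$ acts by right translation.

\begin{lemma}\label{lemma: induction local}
If $W$ is locally integral then so is $\Ind_P^GW$.
\end{lemma}

\begin{proof}
Fix $K$ and a finite set $R$ of representatives for $P\backslash G/K$. For $x\in R$, put $J_x=P\cap xKx^{-1}$ and let $\bar J_x$ be its image in $M$. If $f$ is fixed by $K$ then
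\[
([KgK]f)(x)=\sum_{y\in xKgK/K}f(y).
\]
The index set is a union of $J_x$-orbits. Each orbit contains a point $hx'K$ with $h\in P$ and $x'\in R$, whose stabilizer is $J_x\cap hJ_{x'}h^{-1}$. Let $m$ be the image of $h$ in $M$. The map
\[
J_x/(J_x\cap hJ_{x'}h^{-1})\to\bar J_x/(\bar J_x\cap m\bar J_{x'}m^{-1})
\]
is an equivariant surjection of transitive $J_x$-sets. So the orbit contributes an integer multiple of $[\bar J_xm\bar J_{x'}]f(x')$, which is bounded independently of $m$ by Lemma~\ref{lemma: coefficients}(c). Hence the operators $[KgK]$ are bounded.
\end{proof}

\begin{lemma}\label{lemma: induction seminorm}
Suppose that the centre of $M$ acts trivially on $W$ and that $W$ has no non-zero $M$-invariant seminorm. Then $\Ind_P^GW$ has no non-zero $G$-invariant seminorm.
\end{lemma}

\begin{proof}
Let $\bar U$ be the unipotent radical of the opposite parabolic subgroup. For a compact open subset $C\subseteq\bar U$ and $w\in W$, let $f_{C,w}$ be the element of $\Ind_P^GW$ which is supported in $PC$ and equals $w$ on $C$. Then
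\[
mf_{C,w}=f_{mCm^{-1},mw}\quad(m\in M),\qquad u^{-1}f_{C,w}=f_{Cu,w}\quad(u\in\bar U).
\]
Let $\|\cdot\|$ be an invariant seminorm and put $\|w\|'=\sup_C\|f_{C,w}\|$.

To see that this is finite, fix a compact open subgroup $C_0$ of $\bar U$ and an element $z$ of the centre of $M$ which contracts $\bar U$. For $k$ large, $C$ is a finite disjoint union of cosets $z^kC_0z^{-k}u$, and the function attached to such a coset is $u^{-1}z^kf_{C_0,w}$. Thus $\|w\|'=\|f_{C_0,w}\|$.

It follows that $\|\cdot\|'$ is an $M$-invariant seminorm, so it is zero. The translates of $P\bar U$ cover $G$, so the functions $f_{C,w}$ generate $\Ind_P^GW$. Therefore $\|\cdot\|=0$.
\end{proof}

\subsection{Degenerate principal series}\label{subsection: series}

\begin{definition}\label{definition: V}
Let $n\geq 2$ and let $\chi,\psi:L^\times\to E^\times$ be smooth characters with $|\psi|=|\chi|^n$. Let $V(\chi,\psi)$ be the space of locally constant functions $\varphi:L^n\setminus\{0\}\to E$ such that $\varphi(tx)=\psi(t)\varphi(x)$ for $t\in L^\times$. The group $\GL(n,L)$ acts on it by
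\[
(g\varphi)(x)=\chi(\det g)\,\varphi(g^{-1}x).
\]
The \emph{slope} of $V(\chi,\psi)$ is $\rho=v(\chi(p))$. For $c\in E^\times$ we write $V_c$ for the unramified representation $V(c^{\val},c^{n\val})$.
\end{definition}

Thus $v(\chi(t))=\rho\,v(t)$ for all $t\in L^\times$. The central character of $V(\chi,\psi)$ is $\chi^n\psi^{-1}$. It takes values in $\OE^\times$, and for $V_c$ it is trivial.

Put $\omega(t)=q^{-\val(t)}$ and $S=\oo^n\setminus\varpi\oo^n$. We use three standard facts, which apply to our coefficients by way of an isomorphism $\bar\QQ_p\cong\mathbb{C}$.
\begin{enumerate}
\item[(i)] The pairing $\langle\varphi,\varphi'\rangle=\int_S\varphi\varphi'\,dx$ identifies the contragredient of $V(\chi,\psi)$ with $V(\chi^{-1}\omega^{-1},\psi^{-1}\omega^{-n})$, which has slope $d-\rho$.
\item[(ii)] $V(\chi,\psi)$ is irreducible unless $\psi=1$ or $\psi=\omega^{-n}$ \cite[Theorem~4.2]{Ze}. In particular it is irreducible if $\rho\notin\{0,d\}$.
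\item[(iii)] The contragredient of an irreducible representation of $\GL(n,L)$ is isomorphic to its twist by $g\mapsto{}^tg^{-1}$ (Gelfand and Kazhdan \cite{GeK}). Hence one is integral if and only if the other is.
\end{enumerate}
If $\rho=0$ then $|\varphi|$ is a function on $\PP^{n-1}(L)$, and $\sup_S|\varphi|$ is an invariant norm.

The next proposition can be read off from Dat's criterion, but it also has a short direct proof.

\begin{proposition}\label{proposition: locally integral}
If $0\leq\rho\leq d$ then $V(\chi,\psi)$ is locally integral.
\end{proposition}

\begin{proof}
For $z\in\bar\QQ_p^\times$ consider $V(\chi z^{\val},\psi z^{n\val})$, which has slope $\rho(z)=\rho+\val(p)v(z)$. Restriction to $S$ identifies this representation and its contragredient with spaces of functions that do not depend on $z$. The action of $\GL(n,\oo)$ and the pairing do not depend on $z$ either. Fix $\varphi$ and $\varphi'$ in these two spaces, and an open subgroup $K\subseteq\GL(n,\oo)$ fixing both. For each $g$, the function
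\[
m_g(z)=\langle[KgK]\varphi,\varphi'\rangle=\langle\varphi,[Kg^{-1}K]\varphi'\rangle
\]
is a Laurent polynomial in $z$.

If $\rho(z)=0$ then $[KgK]\varphi$ is a $K$-fixed function with supremum at most $\sup_S|\varphi|$. So $|m_g(z)|$ is bounded independently of $g$ and $z$. The second expression for $m_g$ gives the same conclusion if $\rho(z)=d$. A bound for a Laurent polynomial on a circle bounds each of its monomials there, so a bound on these two circles holds on the annulus between them. That annulus contains $z=1$. Now apply Equation~\eqref{equation: coefficient} and Lemma~\ref{lemma: coefficients}.
\end{proof}

\section{Balanced distributions}\label{section: distributions}

Throughout Section~\ref{section: distributions} we fix a real number $\rho$ with $0<\rho<\frac12$. We put
\begin{equation}\label{equation: constants}
\kappa=\frac{p-1}{(p+1)\ln p},\qquad\sigma=\frac{\rho}{1-\kappa}.
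\end{equation}
The function $\ln x-2(x-1)/(x+1)$ vanishes at $x=1$ and has derivative $(x-1)^2/(x(x+1)^2)$. Therefore
\begin{equation}\label{equation: gain}
0<\kappa<\tfrac12\qquad\text{and}\qquad\sigma<2\rho .
\end{equation}

\subsection{Frames and boxes}\label{subsection: frames}

A \emph{distribution} on $\oo^2$ or on $L^2$ is an $E$-linear form $\nu$ on the locally constant functions with compact support. We write $\nu(B)$ for its value on the characteristic function $\one_B$.

\begin{definition}\label{definition: balanced}
A \emph{frame} is an $\oo$-basis $\ee=(e_1,e_2)$ of $\oo^2$. For integers $a,b\geq0$, a \emph{box of size $(a,b)$} is a coset in $\oo^2$ of $p^a\oo e_1+p^b\oo e_2$, for some frame $\ee$. A distribution $\nu$ on $\oo^2$ is \emph{balanced} if
\[
v(\nu(B))\geq-\rho(a+b)
\]
for all $a$ and $b$ and every box $B$ of size $(a,b)$.
\end{definition}

The definition gives $v(\nu(B))\geq-2\rho m$ for a box of size $(m,m)$. Our aim is to replace $2\rho$ by $\sigma$. Until Theorem~\ref{theorem: growth} is proved, $\nu$ is a fixed non-zero balanced distribution.

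\subsection{Lipschitz functions}\label{subsection: lipschitz}

Let $k\geq 0$ be real. We say that $\varphi:\oo^r\to\OE$ has \emph{modulus $k$} if $v(\varphi(x)-\varphi(x'))\geq m-k$ whenever $x-x'\in p^m\oo^r$. A \emph{Lipschitz function} is a scalar multiple of a function of modulus $0$. The following construction is that of \cite{AV,Vi}.

\begin{lemma}\label{lemma: integration}
Let $\varphi$ be a Lipschitz function on $\oo^2$. The sums $S_m=\sum_B\varphi(x_B)\nu(B)$, where $B$ runs over the cosets of $p^m\oo^2$ and $x_B\in B$, converge to a limit $\nu(\varphi)$ which does not depend on the points $x_B$. This extends $\nu$ linearly, and the following hold.
\begin{enumerate}
\item[(a)] If $\varphi$ has modulus $0$ then $v(\nu(\varphi))\geq-2\rho$.
\item[(b)] If $\varphi(xe_1+ye_2)=\phi(x)\phi'(y)$ for some frame $\ee$, where $\phi$ and $\phi'$ have moduli $k$ and $k'$, then $v(\nu(\varphi))\geq-\rho(k+k'+2)$.
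\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\varphi$ has modulus $0$. Then $v(S_0)\geq0$ and, for any choice of points,
\[
v(S_{m+1}-S_m)\geq m-2\rho(m+1).
\]
Since $2\rho<1$, this proves convergence, independence of the points, and (a).

For (b), let $\phi_a$ be obtained by sampling $\phi$ at one point of each coset of $p^a\oo$, and put $\delta_a=\phi_a-\phi_{a-1}$, with $\phi_{-1}=0$. Then $\delta_a$ is constant on the cosets of $p^a\oo$, and its values have valuation at least $\max(0,a-1-k)$. Define $\delta'_b$ from $\phi'$ in the same way. We have $\nu(\varphi)=\lim_m\sum_{a,b\leq m}\nu(\delta_a\otimes\delta'_b)$, and Definition~\ref{definition: balanced} gives
\begin{align*}
v(\nu(\delta_a\otimes\delta'_b))&\geq\bigl(\max(0,a-1-k)-\rho a\bigr)+\bigl(\max(0,b-1-k')-\rho b\bigr)\\
&\geq-\rho(k+1)-\rho(k'+1).\qedhere
\end{align*}
\end{proof}

Note that the extension of $\nu$ does not depend on a frame. This is where the hypothesis $\rho<\frac12$ is essential.

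\subsection{Amice transforms}\label{subsection: amice}

Fix a $\ZZ_p$-basis $\varepsilon_1,\ldots,\varepsilon_d$ of $\oo$. For $x=\sum_rx_r\varepsilon_r\in\oo$ and $i\in\NN^d$, put $\binom xi=\prod_r\binom{x_r}{i_r}$ and $|i|=\sum_ri_r$. Let $X=(X_1,\ldots,X_d)$ and $Y=(Y_1,\ldots,Y_d)$ be variables, and write $(1+X)^x=\prod_r(1+X_r)^{x_r}=\sum_i\binom xiX^i$.

\begin{definition}\label{definition: amice}
The \emph{Amice transform} of $\nu$ in the frame $\ee$ is the power series $A_\ee=\sum_{i,j}a_{ij}X^iY^j$ obtained by applying $\nu$, coefficient by coefficient, to
\[
xe_1+ye_2\longmapsto(1+X)^x(1+Y)^y .
\]
For real numbers $s,t>0$ we put
\begin{equation}\label{equation: gauss}
w_\ee(s,t)=\inf_{i,j}\bigl(v(a_{ij})+s|i|+t|j|\bigr).
\end{equation}
\end{definition}

\begin{lemma}\label{lemma: amice}
Let $\ee$ be any frame.
\begin{enumerate}
\item[(a)] The terms in \eqref{equation: gauss} tend to infinity, and for $0<s,t\leq1$ we have
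\[
w_\ee(s,t)\geq\rho\log_p(st)-2\rho .
\]
\item[(b)] If $B$ is a coset of $p^m\oo^2$ then $v(\nu(B))\geq w_\ee(p^{-m},p^{-m})-2d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x,h\in\ZZ_p$ we have $\binom{x+h}{l}-\binom xl=\sum_{1\leq r\leq l}\binom hr\binom x{l-r}$ and $v(\binom hr)\geq v(h)-v(r)$. So the function $\binom xi$ on $\oo$ has modulus $\log_p(1+|i|)$, and Lemma~\ref{lemma: integration}(b) gives
\[
v(a_{ij})\geq-\rho\log_p(1+|i|)-\rho\log_p(1+|j|)-2\rho .
\]
If $s\leq1$ and $l\geq0$ then $1+l\leq(1+sl)/s$. Also $\rho\log_p(1+sl)\leq sl$, because $\rho<\ln 2$. Thus $sl-\rho\log_p(1+l)\geq\rho\log_ps$, and (a) follows.

For (b), use $\ee$ to identify $\oo^2$ with $\ZZ_p^{2d}$, and consider the Mahler expansion $\one_B(z)=\sum_{l\in\NN^{2d}}c_l\binom zl$. Here $c_l=(\prod_r\Delta_r^{l_r}\one_B)(0)$, where $\Delta_r$ is the difference operator in the $r$-th coordinate. We have $\Delta_r^{p^m}\equiv(1+\Delta_r)^{p^m}-1$ modulo $p$. So $\Delta_r^{p^m}$ takes a $\ZZ$-valued function of period $p^m$ to $p$ times such a function. Hence
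\[
v(c_l)\geq\sum_r\lfloor l_r/p^m\rfloor\geq p^{-m}|l|-2d .
\]
In particular $v(c_l)-\log_p(1+|l|)\to\infty$, so the tails of the expansion are arbitrarily small multiples of functions of modulus $0$. By Lemma~\ref{lemma: integration}(a) we may integrate term by term. This gives $\nu(B)=\sum_lc_la_l$, and (b) follows.
\end{proof}

Since $\nu\neq0$, part (b) shows that $A_\ee\neq0$. Thus $w_\ee$ is finite and concave, and locally it is the minimum of finitely many affine functions. We write $\partial^-w_\ee$ and $\partial^+w_\ee$ for its left and right derivatives with respect to $t$.

These derivatives are determined by an initial form. Fix $s$ and $t$. Formula \eqref{equation: gauss} defines a valuation $w$ on the ring of those power series for which its terms tend to infinity. The associated graded ring is the polynomial ring $(\gr E)[X,Y]$, where $\gr E$, the graded ring of $(E,v)$, is a domain of characteristic $p$. The \emph{initial form} $\ini(A_\ee)$ is the sum of the classes of the terms at which the minimum is attained. Let $\Omega$ be the fraction field of $(\gr E)[X]$, and regard $\ini(A_\ee)$ as a non-zero element of $\Omega[Y]$. Then
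\begin{equation}\label{equation: slopes}
\partial^-w_\ee(s,t)=\deg\ini(A_\ee),\qquad\partial^+w_\ee(s,t)=\mult_{0}\ini(A_\ee).
\end{equation}
Here $\deg$ is the total degree in $Y$, and $\mult_y$ is the order of vanishing at $y\in\Omega^d$.

\subsection{Change of frame}\label{subsection: change}

We use the Schwartz--Zippel inequality with multiplicities \cite{DKSS}. It says that if $Q$ is a non-zero polynomial in $d$ variables over a field, and $T$ is a finite subset of that field, then
\begin{equation}\label{equation: SZ}
\sum_{y\in T^d}\mult_yQ\leq(\#T)^{d-1}\deg Q .
\end{equation}

\begin{lemma}\label{lemma: shear}
Suppose that $t=p^js\leq1$, where $j\geq0$ is an integer. For every frame $\ee$ there is a frame $\ee'$ such that
\[
w_{\ee'}(s,t)=w_\ee(s,t)\qquad\text{and}\qquad\partial^+w_{\ee'}(s,t)\leq\tfrac1p\,\partial^-w_\ee(s,t).
\]
\end{lemma}

\begin{proof}
For $b\in\oo$ consider the frame $\ee_b=(e_1,e_2+p^jbe_1)$. Since $xe_1+ye_2=(x-p^jby)e_1+y(e_2+p^jbe_1)$, we have
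\[
A_\ee(X,Y)=A_{\ee_b}(X,Y'),\qquad\text{where}\quad1+Y'_r=(1+Y_r)(1+X)^{p^jb\varepsilon_r}.
\]
Let $\xi:\oo/p\oo\to\Omega$ be the $\FF_p$-linear map with $\xi(\varepsilon_r)=X_r^{p^j}$, and put
\[
y_b=(\xi(b\varepsilon_1),\ldots,\xi(b\varepsilon_d))\in\Omega^d .
\]
The polynomial $(1+X_r)^{p^j}-1-X_r^{p^j}$ has valuation $w$ at least $1+s>t$. It follows that $w(Y'_r)=t$ and that the initial form of $Y'_r$ is $Y_r+\xi(b\varepsilon_r)$. So the substitution $Y\mapsto Y'$ does not decrease $w$, and it induces the automorphism $Y\mapsto Y+y_b$ of the graded ring. Consequently it preserves $w$, and
\[
w_{\ee_b}(s,t)=w_\ee(s,t),\qquad\ini(A_\ee)(Y)=\ini(A_{\ee_b})(Y+y_b).
\]
By Equation~\eqref{equation: slopes}, $\partial^+w_{\ee_b}(s,t)$ is the multiplicity of $\ini(A_\ee)$ at $-y_b$.

We claim that $y_{\varepsilon_1},\ldots,y_{\varepsilon_d}$ is a basis of $\Omega^d$. The determinant of the matrix $(\xi(\varepsilon_r\varepsilon_{r'}))$ is a polynomial over $\FF_p$, evaluated at the algebraically independent elements $\xi(\varepsilon_r)$. So it suffices to find one linear form $\xi_0:\oo/p\oo\to\FF_p$ for which the pairing $\xi_0(ab)$ is non-degenerate. The reduction of $a\mapsto\operatorname{tr}_{L/\QQ_p}(a/\delta)$ is such a form, where $\delta$ generates the different. This proves the claim.

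After a linear change of the variables $Y$, the points $-y_b$ therefore form the grid $\FF_p^d$. By \eqref{equation: SZ}, the multiplicity of $\ini(A_\ee)$ at one of them is at most $\frac1p\deg\ini(A_\ee)$. Take $\ee'=\ee_b$ for the corresponding $b$.
\end{proof}

\begin{proposition}\label{proposition: direction}
Let $\ee$ be a frame, let $0<s\leq1$, and let $D$ be the left derivative at $s$ of the function $s'\mapsto w_\ee(s',s')$. For every integer $j\geq0$ with $p^js\leq1$ there is a frame $\ee_j$ such that
\begin{equation}\label{equation: direction}
w_{\ee_j}(s,p^js)\leq w_\ee(s,s)+j\,\frac{p-1}{p+1}\,sD,\qquad\partial^+w_{\ee_j}(s,p^js)\leq\frac{D}{(p+1)p^j}.
\end{equation}
\end{proposition}

\begin{proof}
We begin with $j=0$. The number $D$ is the largest total degree in $X$ and $Y$ of a monomial in the initial form of $A_\ee$ at $(s,s)$. If one of these monomials has degree at most $D/(p+1)$ in $X$, we take $\ee_0=(e_2,e_1)$. Otherwise all of them have degree at most $pD/(p+1)$ in $Y$, and Lemma~\ref{lemma: shear} provides $\ee_0$.

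Now suppose that $\ee_j$ has been found and that $p^{j+1}s\leq1$. By concavity,
\[
w_{\ee_j}(s,p^{j+1}s)\leq w_{\ee_j}(s,p^js)+(p^{j+1}-p^j)\,s\,\frac{D}{(p+1)p^j}=w_{\ee_j}(s,p^js)+\frac{p-1}{p+1}\,sD
\]
and
\[
\partial^-w_{\ee_j}(s,p^{j+1}s)\leq\frac{D}{(p+1)p^j}.
\]
Lemma~\ref{lemma: shear}, applied to $\ee_j$ at $(s,p^{j+1}s)$, provides $\ee_{j+1}$.
\end{proof}

\subsection{Growth of balanced distributions}\label{subsection: growth}

\begin{theorem}\label{theorem: growth}
Let $0<\rho<\frac12$, and let $\sigma<2\rho$ be given by Equation~\eqref{equation: constants}. If $\nu$ is a balanced distribution on $\oo^2$, and $B$ is a coset of $p^m\oo^2$ with $m\geq1$, then
\[
v(\nu(B))\geq-\sigma m-3\rho-2d .
\]
\end{theorem}

\begin{proof}
We may suppose that $\nu\neq0$. Fix a frame $\ee$ and put $u(x)=-w_\ee(p^{-x},p^{-x})$ for real $x>0$. This function is continuous and piecewise smooth. With $s=p^{-x}$ and $D$ as in Proposition~\ref{proposition: direction}, its right derivative is $u'(x)=sD\ln p\geq 0$.

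Apply Proposition~\ref{proposition: direction} with $j=\lfloor x\rfloor$, so that $p^{-1}<p^js\leq1$. Lemma~\ref{lemma: amice}(a) holds in the frame $\ee_j$, so
\[
-\rho x-3\rho\ \leq\ w_{\ee_j}(s,p^js)\ \leq\ -u(x)+x\,\frac{p-1}{p+1}\,sD .
\]
In other words,
\begin{equation}\label{equation: differential}
u(x)\leq\rho x+3\rho+\kappa\,x\,u'(x).
\end{equation}

Put $y(x)=u(x)-\sigma x-3\rho$. Since $\sigma=\rho+\kappa\sigma$, Equation~\eqref{equation: differential} reads $y(x)\leq\kappa xy'(x)$. Hence $x^{-1/\kappa}y(x)$ is non-decreasing. On the other hand, Lemma~\ref{lemma: amice}(a) gives $y(x)\leq2\rho x$, so $x^{-1/\kappa}y(x)\leq2\rho x^{1-1/\kappa}$. The right side tends to $0$ as $x\to\infty$. Therefore $y(x)\leq0$ for all $x>0$.

In particular $u(m)\leq\sigma m+3\rho$, and Lemma~\ref{lemma: amice}(b) completes the proof.
\end{proof}

\begin{corollary}\label{corollary: plane}
Let $0<\rho<\frac12$ and let $\nu$ be a distribution on $L^2$ such that
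\[
v\bigl(\nu(x+g\oo^2)\bigr)\geq-\rho\,v(\det g)
\]
for all $x\in L^2$ and $g\in\GL(2,L)$. Then $\nu=0$.
\end{corollary}

\begin{proof}
Fix $x\in L^2$ and $k\in\ZZ$. For each $m\geq1$, the distribution
\[
B\longmapsto p^{\lceil2\rho(k-m)\rceil}\,\nu(x+p^{k-m}B)
\]
on $\oo^2$ is balanced. Theorem~\ref{theorem: growth}, with $B=p^m\oo^2$, gives
\[
v\bigl(\nu(x+p^k\oo^2)\bigr)\geq(2\rho-\sigma)m-2\rho k-3\rho-2d-1 .
\]
Let $m\to\infty$ and use \eqref{equation: gain}.
\end{proof}

\section{Invariant seminorms}\label{section: seminorms}

\subsection{General linear groups}\label{subsection: GLn}

Let $V=V(\chi,\psi)$. For a compact open subset $B\subseteq L^{n-1}$, define $f_B\in V$ by
\[
f_B(x',x_n)=\begin{cases}\psi(x_n)\,\one_B(x'/x_n),&x_n\neq0,\\0,&x_n=0.\end{cases}
\]
We regard the affine group of $L^{n-1}$ as the subgroup of $\GL(n,L)$ that preserves the last coordinate. For $h$ in this subgroup,
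\begin{equation}\label{equation: affine}
hf_B=\chi(\det h)\,f_{hB}.
\end{equation}
Put $f_0=f_{\oo^{n-1}}$. The affine translates of $f_0$ span the functions supported in the chart $x_n\neq0$ of $\PP^{n-1}(L)$, and the translates of this chart cover $\PP^{n-1}(L)$. So $f_0$ generates $V$, and an invariant seminorm which vanishes at $f_0$ is zero.

\begin{theorem}\label{theorem: GLn}
Let $L$ be an extension of $\QQ_p$ of finite degree $d$, and let $n\geq3$. Suppose that the slope of $V(\chi,\psi)$ satisfies
\[
0<\rho<\tfrac12\qquad\text{or}\qquad d-\tfrac12<\rho<d .
\]
Then $V(\chi,\psi)$ is an irreducible locally integral representation of $\GL(n,L)$ with no non-zero invariant seminorm. In particular, it is not integral.
\end{theorem}

\begin{proof}
Irreducibility is fact (ii) of Section~\ref{subsection: series}, and local integrality is Proposition~\ref{proposition: locally integral}. By facts (i) and (iii), we may suppose that $0<\rho<\frac12$.

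Suppose there is a non-zero invariant seminorm, scaled so that $\|f_0\|=1$. The field $E$ is complete and discretely valued, so the Hahn--Banach theorem gives a linear form $\lambda$ on $V$ with $\lambda(f_0)=1$ and $|\lambda(f)|\leq\|f\|$ for all $f$. Define a distribution on $L^2$ by
\[
\nu(B)=\lambda(f_{B\times\oo^{n-3}}).
\]
Given $x\in L^2$ and $g\in\GL(2,L)$, let $h$ be the affine transformation of $L^{n-1}$ which is $z\mapsto x+gz$ on the first two coordinates and the identity on the others. By Equation~\eqref{equation: affine},
\[
v\bigl(\nu(x+g\oo^2)\bigr)=v(\lambda(hf_0))-v(\chi(\det g))\geq-\rho\,v(\det g).
\]
So $\nu=0$ by Corollary~\ref{corollary: plane}. This contradicts $\nu(\oo^2)=\lambda(f_0)=1$.
\end{proof}

\begin{remark}\label{remark: unramified}
Theorem~\ref{theorem: GLn} applies to the spherical representation $V_c$ of $\PGL(n,L)$ whenever $0<v(c)<\frac12v(\varpi)$.
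\end{remark}

\subsection{Split groups}\label{subsection: split}

\begin{theorem}\label{theorem: split}
Let $G$ be the group of $L$-points of a split connected reductive group whose Dynkin diagram has two vertices joined by a simple edge. Then, for $E$ large enough, $G$ has an irreducible representation which is locally integral but not integral. It can be taken to be a subquotient of an unramified principal series, and so of depth zero.
\end{theorem}

\begin{proof}
Let $P$ be the standard parabolic subgroup whose Levi component $M$ has these two simple roots. The adjoint quotient gives an open homomorphism $M\to\PGL(3,L)$. Its image contains that of $\SL(3,L)$, so it has finite index. Choose $c$ with $0<v(c)<\frac12v(\varpi)$, and let $W$ be the pull-back to $M$ of the representation $V_c$ of $\PGL(3,L)$. Then $W$ is contained in an unramified principal series of $M$, and the centre of $M$ acts trivially on it.

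The representation $W$ is locally integral by Lemma~\ref{lemma: coefficients}(b). Indeed, if $J\subseteq M$ is a compact open subgroup and bars denote images in $\PGL(3,L)$, then $\iota(J,m,J)$ is an integer multiple of $\iota(\bar J,\bar m,\bar J)$.

Moreover, $W$ has no non-zero $M$-invariant seminorm. For the maximum of the finitely many $\PGL(3,L)$-translates of such a seminorm would contradict Theorem~\ref{theorem: GLn}.

By Lemmas~\ref{lemma: induction local} and \ref{lemma: induction seminorm}, $\Ind_P^GW$ is locally integral and has no non-zero invariant seminorm. It is contained in an unramified principal series of $G$, so it has finite length. After enlarging $E$ we may choose an irreducible quotient $\pi$. Then $\pi$ is locally integral by Lemma~\ref{lemma: coefficients}. An invariant norm on $\pi$ would pull back to a non-zero invariant seminorm on $\Ind_P^GW$, so $\pi$ is not integral.
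\end{proof}

\section{Coefficient systems}\label{section: coefficient systems}

For a representation presented by a coefficient system on the tree of $\PGL(2)$, Vign\'eras showed that integrality is equivalent to the existence of an equivariant system of lattices in which the lattice at an edge is the one induced from either of its vertices \cite{V1}. In this section we show that the coefficient system of $V_c$ has such lattices. The method is to compare $L$ with a field of characteristic $p$. Throughout, $c\in E$ satisfies $0<v(c)<v(q)$.

\subsection{Comparison with equal characteristic}\label{subsection: equal}

Let $L'=\FF_q((t))$ and $\oo'=\FF_q[[t]]$. Definition~\ref{definition: V} makes sense over $L'$ and gives a representation $V'_c$ of $\GL(n,L')$, which is irreducible by \cite[Theorem~4.2]{Ze}. The linear form in the next proof is the classical Epstein series of the projective line, summed $p$-adically.

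\begin{lemma}\label{lemma: equal}
The representation $V'_c$ has an invariant norm.
\end{lemma}

\begin{proof}
Let $\Gamma=\FF_q[t^{-1}]^n$, so that $(L')^n=\Gamma\oplus t(\oo')^n$. For a lattice $\Lambda=g(\oo')^n$, put $\ell(\Lambda)=\val(\det g)$ and $h(\Lambda)=\dim_{\FF_q}(\Gamma\cap\Lambda)$. Then $h(\Lambda)\geq\max(0,n-\ell(\Lambda))$ by Riemann--Roch. So
\[
\theta(\Lambda)=c^{\ell(\Lambda)}q^{h(\Lambda)}
\]
lies in $\OE$, and it tends to $0$ as $|\ell(\Lambda)|\to\infty$.

Let $\varphi\in V'_c$ and let $A$ be a compact open subset of $(L')^n\setminus\{0\}$. For $j$ large, $\varphi\one_{t^{-j}A}$ is invariant under translation by $t(\oo')^n$. Its sum over $\Gamma$ is then its integral, for the Haar measure giving $t(\oo')^n$ volume $1$. This integral is $(q/c)^{nj}\int_A\varphi$, which tends to $0$. Therefore the limit
\[
\lambda(\varphi)=\lim_{j\to\infty}\ \sum_{0\neq\gamma\in\Gamma\cap t^{-j}\Lambda}\varphi(\gamma)
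\]
exists and does not depend on the lattice $\Lambda$.

Let $\varphi_0\in V'_c$ be equal to $1$ on $(\oo')^n\setminus t(\oo')^n$. If $\Lambda=g(\oo')^n$ then $g\varphi_0$ equals $c^{\ell(t^j\Lambda)}$ on $t^j\Lambda\setminus t^{j+1}\Lambda$. Hence
\[
\lambda(g\varphi_0)=(1-c^{-n})\sum_{j\in\ZZ}\theta(t^j\Lambda).
\]
This is bounded independently of $g$. It is not zero for $g=1$, because the term with $j=1$ then has strictly smaller valuation than the others. Since $V'_c$ is irreducible, $\sup_g|\lambda(g\varphi)|$ is finite for every $\varphi$ and defines an invariant norm.
\end{proof}

\subsection{Lattices in coefficient systems}\label{subsection: lattices}

The vertices of the building of $\PGL(n,L)$ are the homothety classes $x=[\Lambda]$ of lattices in $L^n$. Let $V_c(x)$ be the subspace of $V_c$ fixed by $1+\varpi\End_\oo(\Lambda)$. For a facet $\tau$, let $V_c(\tau)$ be the intersection of the spaces $V_c(x)$ over the vertices $x$ of $\tau$. These finite-dimensional spaces, with the inclusions between them, form the coefficient system of level zero which Schneider and Stuhler attach to $V_c$ \cite{SS}.

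\begin{theorem}\label{theorem: coefficient systems}
Suppose that $0<v(c)<v(q)$. There are $\OE$-lattices $\Theta(\tau)\subseteq V_c(\tau)$ such that $g\Theta(\tau)=\Theta(g\tau)$ for all $g\in\GL(n,L)$, and such that
\[
\Theta(\tau)=\Theta(\tau')\cap V_c(\tau)
\]
whenever $\tau'$ is a face of $\tau$. Nevertheless, if $n\geq3$ and $v(c)<\frac12v(\varpi)$ then $V_c$ is not integral.
\end{theorem}

\begin{proof}
The last assertion is Theorem~\ref{theorem: GLn}. For the first, it suffices to find an equivariant family of norms $N_x$ on the spaces $V_c(x)$ such that $N_x=N_y$ on $V_c(x)\cap V_c(y)$ whenever $x$ and $y$ are adjacent. We may then take unit balls.

Let $x_0=[\oo^n]$. Restriction to $\oo^n\setminus\varpi\oo^n$ identifies $V_c(x_0)$ with the space $\mathcal{F}$ of $E$-valued functions on $\PP^{n-1}(\FF_q)$. The stabilizer of $x_0$ acts on $\mathcal{F}$ through $\GL(n,\FF_q)$. The same is true over $L'$, so the norm of Lemma~\ref{lemma: equal} restricts to a $\GL(n,\FF_q)$-invariant norm $N$ on $\mathcal{F}$. We may therefore define an equivariant family by $N_{gx_0}(\varphi)=N(g^{-1}\varphi)$.

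Every edge is a translate of $\{x_0,g_kx_0\}$ for some $0<k<n$, where $g_k(y,z)=(\varpi y,z)$ on $L^k\times L^{n-k}$. An element $\varphi$ of $\mathcal{F}$ lies in $V_c(g_kx_0)$ if and only if there are functions $\varphi_1$ on $\PP^{k-1}(\FF_q)$ and $\varphi_2$ on $\PP^{n-k-1}(\FF_q)$ for which the first of the following formulas holds. In that case the second one holds too.
\[
\varphi(\bar y,\bar z)=\begin{cases}\varphi_1(\bar y),&\bar y\neq0,\\\varphi_2(\bar z),&\bar y=0,\end{cases}
\qquad
(g_k^{-1}\varphi)(\bar y,\bar z)=\begin{cases}c^{-k}\varphi_2(\bar z),&\bar z\neq0,\\c^{n-k}\varphi_1(\bar y),&\bar z=0.\end{cases}
\]
These formulas depend only on $q$ and $c$, and they are the same over $L'$. There $N(g_k^{-1}\varphi)=N(\varphi)$, since $N$ is the restriction of an invariant norm. So the same identity holds over $L$, which is the required compatibility.
\end{proof}

\section{Examples}\label{section: examples}

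\subsection{$\GL(n,\QQ_p)$}\label{example: Qp}

Over $\QQ_p$, the two intervals of Theorem~\ref{theorem: GLn} cover all but three of the slopes in $[0,1]$.

\begin{corollary}\label{corollary: Qp}
Let $n\geq3$ and let $V(\chi,\psi)$ be an irreducible representation of $\GL(n,\QQ_p)$ of slope $\rho$. It is locally integral if $0\leq\rho\leq1$. It is integral if $\rho\in\{0,1\}$, and it is not integral if $\rho\notin\{0,\frac12,1\}$.
\end{corollary}

\begin{proof}
The first assertion is Proposition~\ref{proposition: locally integral}. By facts (i) and (iii) of Section~\ref{subsection: series}, it is enough to prove the others for $\rho<\frac12$. The case $\rho=0$ was noted there, and the case $0<\rho<\frac12$ is Theorem~\ref{theorem: GLn}.

Finally, $\ZZ_p^{n-1}$ is a disjoint union of translates of $p\ZZ_p\times\ZZ_p^{n-2}$. By Equation~\eqref{equation: affine}, any invariant seminorm satisfies $\|f_0\|\leq p^\rho\|f_0\|$. So it is zero if $\rho<0$.
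\end{proof}

For a concrete case, take $n=3$ and $c=p^{1/3}$. Then $V_c$ is the space of locally constant functions on $\QQ_p^3\setminus\{0\}$ with $\varphi(tx)=p^{\val(t)}\varphi(x)$. The double cosets of $\operatorname{diag}(p,1,1)$ and $\operatorname{diag}(p,p,1)$ act on its spherical vector by
\[
(p+1)c+p^2c^{-2}\qquad\text{and}\qquad c^2+(p^2+p)c^{-1}
\]
respectively. Both numbers are integral, and every Hecke module of $V_c$ has a stable lattice. Yet the $\OE$-span of the translates of the spherical vector is the whole of $V_c$, since the seminorm that it defines is zero.

\subsection{$\GL(n,\QQ_2)$}\label{example: Q2}

When $p=2$ and $n\geq4$, the slope $\frac12$ can be excluded by an identity among functions on $(\ZZ/4)^3$. The argument does not use Section~\ref{section: distributions}, so it gives a second and elementary source of counterexamples.

\begin{proposition}\label{proposition: Q2}
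Let $n\geq4$. An irreducible representation $V(\chi,\psi)$ of $\GL(n,\QQ_2)$ is integral if and only if its slope is $0$ or $1$.
\end{proposition}

\begin{proof}
We show that there is no invariant norm when $0<\rho<\frac23$. The other slopes are then dealt with as in Corollary~\ref{corollary: Qp}.

Let $\mathcal{I}_k$ be the $\ZZ$-span of the characteristic functions of the cosets of subgroups of index $2^k$ in $(\ZZ/4)^3$. Thus $\mathcal{I}_6$ consists of all $\ZZ$-valued functions. Write $x_i\equiv a_i+2b_i$ modulo $4$, with $a_i,b_i\in\{0,1\}$. We claim that
\begin{equation}\label{equation: identity}
a_1a_2a_3\in\mathcal{I}_2+2\mathcal{I}_4+4\mathcal{I}_6 .
\end{equation}
The claim proves the proposition. Indeed, if $B$ is a coset of index $2^k$ in $\ZZ_2^3$, then Equation~\eqref{equation: affine} gives $\|f_{B\times\ZZ_2^{n-4}}\|=2^{k\rho}\|f_0\|$ for any invariant seminorm. The function $a_1a_2a_3$ is the characteristic function of a coset of index $2^3$. So \eqref{equation: identity} gives
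\[
2^{3\rho}\|f_0\|\leq\max(2^{2\rho},2^{4\rho-1},2^{6\rho-2})\,\|f_0\|,
\]
and hence $\|f_0\|=0$.

We now prove the claim. For $T\subseteq\{1,2,3\}$ put $x_T=\sum_{i\in T}x_i$. Vandermonde's identity gives
\[
\sum_T(-1)^{3-\#T}\binom{x_T}{k}=\sum_{\substack{l_1+l_2+l_3=k\\l_1,l_2,l_3\geq1}}\binom{x_1}{l_1}\binom{x_2}{l_2}\binom{x_3}{l_3}.
\]
Let $H$ be the characteristic function of $3+4\ZZ_2$. Checking the residues modulo $8$ shows that $\binom y3\equiv H(y)+2\binom y5$ modulo $4$. Using the cases $k=3$ and $k=5$ above, we find
\[
a_1a_2a_3\equiv\sum_T(-1)^{3-\#T}H(x_T)+2\sum_{\mathrm{cyc}}\bigl(b_1a_2a_3+b_1a_1a_2a_3+a_1b_2b_3\bigr)\pmod 4,
\]
where the last sum is over the cyclic permutations of the indices. The first sum lies in $\mathcal{I}_2$. It remains to show that, modulo $2$, the second lies in the image $\bar{\mathcal{I}}_4$ of $\mathcal{I}_4$.

The space $\bar{\mathcal{I}}_4$ contains every $\FF_2$-valued function that factors through a quotient group of order $16$. In particular it contains all functions of degree at most one in $b_1,b_2,b_3$. Put $B_k=b_ib_j$, where $\{i,j,k\}=\{1,2,3\}$. Then $\bar{\mathcal{I}}_4$ also contains $B_kh(a_i,a_j)$ for every function $h$. Modulo functions of these two kinds, the quotients $(x_i+x_j,x_k)$ and $(x_1+x_2,x_2+x_3)$ give the further elements
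\begin{align*}
(B_i+B_j)(a_i+a_j)a_k&\equiv B_ia_ia_k+B_ja_ja_k,\\
(B_1+B_2+B_3)(a_1+a_2)(a_2+a_3)&\equiv a_2B_2+\sum_{i\neq k}B_ia_ia_k
\end{align*}
of $\bar{\mathcal{I}}_4$. The sum of these four elements (the first is taken for $k=1,2,3$) is $a_2B_2$. By symmetry, every $a_kB_k$ lies in $\bar{\mathcal{I}}_4$. This proves \eqref{equation: identity}.
\end{proof}

\end{document}
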